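\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sD}{{\mathcal D}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\hD}{\widehat{\mathcal D}}
\newcommand{\hN}{\widehat{\mathcal N}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\rig}{{\rm rig}}

\begin{document}

\title[Higher congruences]{Higher congruences for rational points on local complete intersections over finite fields}
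\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a smooth affine variety over $\F_q$, or a local complete intersection, defined by equations of degree $\le d$. If its projective closure $X$ satisfies $H^0(X,\omega_X(a))=0$, then $|V(\F_q)|$ is divisible by $q^{\lceil a/d\rceil}$, whatever the number of equations. More generally, the Ax--Katz theorem holds on $V$, with $a$ in place of the number of variables. For Fano varieties of large index this yields congruences modulo higher powers of $q$, in every characteristic. The divisibility fails if $V$ is only Gorenstein.
\end{abstract}
\maketitle

\section{Introduction}

Let $k=\F_q$ be a finite field of characteristic $p$. Congruences modulo $q$ for the number of $k$-rational points follow from geometric hypotheses of great generality. One has $|X(k)|\equiv 1$ modulo $q$ for every smooth Fano variety \cite{E1}. The same holds for the special fibre of a regular projective model over a local field, if the cohomology of the generic fibre has coniveau $\ge 1$ in positive degrees \cite{E2}. Esnault and Xu \cite{EX} showed that on a singular model a rational point still exists, while the congruence can be lost.

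Less is known modulo higher powers of $q$. Higher coniveau on the generic fibre does not give the expected congruence, even for regular models \cite{E3}. The basic positive result is the theorem of Ax and Katz \cite{Ax}, \cite{Ka}: the number of common zeros in $k^N$ of polynomials of degrees $d_1,\dots,d_s\le d$ is divisible by $q^{\lceil (N-\sum d_j)/d\rceil}$. It has been refined in \cite{AS}, and made cohomological in \cite{EK} and \cite{WZ}. Every equation lowers the exponent, so the theorem says little about varieties which are far from being complete intersections.

In this note we show that the quantity $N-\sum d_j$ can be replaced by an invariant of the canonical sheaf. For a closed subscheme $V\subset \A^N_k$ of pure dimension $n$, we denote by $X\subset \P^N_k$ its scheme-theoretic closure and by $\omega_X$ the dualizing sheaf. Thus $H^0(X,\omega_X(a))$ is dual to $H^n(X,\sO_X(-a))$. A congruence modulo $q^\kappa$ with $\kappa\le 0$ is understood to be empty.

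\begin{thm}\label{thm1}
Let $V\subset \A^N_k$ be a local complete intersection of pure dimension, whose ideal is generated by polynomials of degree $\le d$. Let $a$ be an integer such that $H^0(X,\omega_X(a))=0$. Then
\[
|V(k)|\equiv 0 \mod q^{\lceil a/d\rceil}.
\]
More generally, if $g_1,\dots,g_s$ are arbitrary polynomials of degrees $d_1,\dots,d_s\le d$, then
\[
\big|\{x\in V(k),\ g_1(x)=\dots=g_s(x)=0\}\big|\equiv 0 \mod q^{\lceil (a-d_1-\dots-d_s)/d\rceil}.
\]
\end{thm}

For $V=\A^N$ one can take $a=N$. This is the Ax--Katz theorem, whose exponent is optimal \cite{Ka}. In general neither the codimension of $V$ nor the number of its equations plays a role. For instance, for the complement of any hyperplane in the Grassmannian of $r$-planes in $k^m$, one has $d=2$ and $a=m-1$.

The scheme $V$ need not be reduced, so it may be an affine part of the special fibre of a regular model. It need not lift to characteristic $0$, and $X$ may have arbitrary singularities at infinity. Nothing is assumed on the intermediate coherent cohomology of $X$. This matters, as even $H^1(X,\sO_X)$ can be nonzero on a smooth Fano variety \cite{WW}. For Fano varieties we obtain the following.

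\begin{thm}\label{thm2}
Let $X\subset \P^N_k$ be smooth, projective and absolutely irreducible of dimension $n\ge 1$, with $\omega_X\cong \sO_X(-i)$ and $i\ge 1$. Let $d\ge 1$ be such that the twisted conormal bundle $N_X^\vee(d)$ is globally generated. One can always take $d=n+2-i$.
\begin{itemize}
\item[(i)] For every hyperplane section $Y$ of $X$, one has $|X(k)|\equiv |Y(k)|$ modulo $q^{\lceil (i-1)/d\rceil}$.
\item[(ii)] One has $|X(k)|\equiv |\P^n(k)|$ modulo $q^{\lceil (3i-2n-1)/d\rceil}$.
\end{itemize}
\end{thm}

We do not claim that the exponent in (ii) is optimal. Our results are bounds for Frobenius eigenvalues. We do not prove the coniveau statements which the generalized Tate conjecture would derive from them.

The proof of Theorem \ref{thm1} computes rigid cohomology with the divided power envelope of $X$ in $\P^N$. The principle of bounding Frobenius by coherent cohomology goes back to Mazur \cite{Ma} and Berthelot--Ogus \cite[\S 8]{BO}; for singular varieties see \cite{Fu} modulo $p$ and \cite{BBE} modulo $q$. Here the relevant coherent cohomology vanishes only in the top degree. We show that in the lower degrees, $O(\log m)$ iterations of Frobenius gain a factor $p^m$, so that these degrees contribute no eigenvalue. The filtration we use is the Nygaard filtration, and our description of it is modelled on \cite[\S 8]{BMS} and \cite[\S 12]{BS}. The polynomials $g_j$ are treated by adding variables, an idea taken from Hou \cite{Hou}. The proof of Theorem \ref{thm2}(ii) uses in addition Deligne's proof of Barth's theorem \cite[\S 9]{FL}, which we apply to the lines through a point.

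\section{Proof of Theorem \ref{thm1}}

Let $W=W(k)$, and normalize the $p$-adic valuation by $v(p)=1$. The rigid cohomology with compact supports $H^*_{\rig,c}(V)$ is finite dimensional over $\Q_p$ \cite{Be}. Its \emph{slopes} are the valuations of the eigenvalues of the absolute Frobenius, viewed as a $\Q_p$-linear map. By the trace formula \cite{ELS}, if all slopes are $\ge\kappa$, then $q^\kappa$ divides $|V(k)|$. So the first assertion of Theorem \ref{thm1} follows from the next proposition.

We write $x_0,\dots,x_N$ for the coordinates of $\P^N$ and $H_j=\{x_j=0\}$, with $H_0$ the hyperplane at infinity. We set $Y=X\cap H_0$, and denote by $\sI$ the ideal sheaf of $X$ in $\P^N_k$.

\begin{prop}\label{prop}
Let $V\subset\A^N_k$ be a local complete intersection of pure dimension $n$, and let $d\ge 1$. Assume that the global sections of $(\sI/\sI^2)(d)$ generate this sheaf over $V$, and that $H^n(X,\sO_X(-a))=0$. Then the slopes of $H^*_{\rig,c}(V)$ are at least $\kappa:=\lceil a/d\rceil$.
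\end{prop}

We may assume that $V$ is not empty. The second hypothesis then forces $n\ge 1$.

Let $P=\P^N_W$, with the Frobenius lift $\phi$ given by $x_j\mapsto x_j^p$. Let $\sJ\subset\sO_P$ be the ideal of $X$, which contains $p$. We write $\gamma_t(f)=f^t/t!$ and define
\[
\sD\subset \sO_P[1/p]
\]
to be the $\sO_P$-subalgebra generated by the $\gamma_t(f)$ for $f\in\sJ$. It is quasi-coherent and has no $p$-torsion. We restrict all sheaves to the topological space $\P^N_k$, on which $\phi$ is the identity. Since $\phi(\sJ)\subset\sJ$, the Frobenius acts on $\sD$. For $m\ge 0$ we set
\[
\sN^m=\{\xi\in\sD,\ \phi(\xi)\in p^m\sD\},\qquad \sQ_m=\sD/\sN^m .
\]
The sheaf $\sQ_m$ is the image of $\sD/p^m\to\phi_*(\sD/p^m)$. Hence it is quasi-coherent and supported on $X$. We denote by $\Gamma^j$ the $j$-th divided power of an $\sO_X$-module.

\begin{claim}\label{nygaard}
The sheaf $\sQ_m$ is a successive extension of at most $m^2$ coherent sheaves. Each of them is a quotient of some $\Gamma^j(\sI/\sI^2)$, with $0\le j<m$, by a subsheaf supported on $Y$.
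\end{claim}

\begin{proof}
Let $\sF^j\subset\sD/p$ be the ideal generated by the products $\prod\gamma_{t_l}(f_l)$ with $f_l\in\sJ$ and $\sum t_l\ge j$. As $\gamma_t(p)\in pW$ for $t\ge1$, the class of $\gamma_t(f)$ in $\sD/p$ depends only on the class of $f$ in $\sI$. We obtain surjections
\begin{equation}\label{gr}
\Gamma^j(\sI/\sI^2)\twoheadrightarrow \sF^j/\sF^{j+1}.
\end{equation}

Fix $x\in X$, put $A=\sO_{P,x}$ and $D=\sD_x$, and write $\sJ_x=(p,f_1,\dots,f_c)$. Then $\sF^j_x$ is spanned over $A$ by the $\gamma_\alpha=\prod_l\gamma_{\alpha_l}(f_l)$ with $|\alpha|\ge j$. If $x\in V$, we choose $(p,f_1,\dots,f_c)$ to be a regular sequence. In that case $A$ is flat over $\Z[T_1,\dots,T_c]_{(p,T)}$ via $T_l\mapsto f_l$, and $D$ is obtained by base change from the divided power algebra in the $T_l$. It follows that \eqref{gr} is an isomorphism over $V$, and that for $x\in V$
\begin{equation}\label{free}
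D/p \text{ is free over } A/(p,f_1^p,\dots,f_c^p), \text{ with basis the } \gamma_{p\alpha}.
\end{equation}

Let $\bar\sN^m$ be the image of $\sN^m$ in $\sD/p$. Since $\sN^m\cap p\sD=p\sN^{m-1}$, there is an exact sequence
\[
0\to\sQ_{m-1}\xrightarrow{p}\sQ_m\to(\sD/p)/\bar\sN^m\to0 .
\]
It therefore suffices to show that $\sF^m\subset\bar\sN^m$, with equality over $V$.

Let $f$ be one of the $f_l$. Write $\gamma_t=\gamma_t(f)$, and let $D_t$ be the $A$-span of $\gamma_0,\dots,\gamma_t$, so that $D_tD_{t'}\subset D_{t+t'}$. We define elements of $A[1/p]$ by
\begin{align*}
u_0&=\phi(f)/p, & u_{e+1}&=(\phi(u_e)-u_e^p)/p,\\
z_0&=f, & z_{e+1}&=p^{p^{e+1}-1}u_e-z_e^p/p .
\end{align*}
By induction, $\phi(z_e)=p^{p^e}u_e$. We claim that
\begin{equation}\label{uz}
u_e\in \Z_{(p)}^\times\,\gamma_{p^{e+1}}+D_{p^{e+1}-1},\qquad z_e\in\Z_{(p)}^\times\,\gamma_{p^e}+pD .
\end{equation}
This is clear for $e=0$, as $\phi(f)\in f^p+pA$. For $t\ge1$ one has
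\[
\phi(\gamma_t)\in\frac{(pt)!}{t!}\gamma_{pt}+pD_{pt-1},\qquad \gamma_t^p=\frac{(pt)!}{(t!)^p}\gamma_{pt}.
\]
The first coefficient has valuation $t$. The second one is divisible by $p$, and has valuation $1$ if $t$ is a power of $p$. In particular $\phi(b)-b^p\in pD_{pt}$ for all $b\in D_t$. Now let $t=p^{e+1}$ and $u_e=\theta\gamma_t+b$, with $\theta\in\Z_{(p)}^\times$ and $b\in D_{t-1}$. Then
\[
pu_{e+1}\equiv \theta\phi(\gamma_t)-\theta^p\gamma_t^p \mod pD_{pt-1}.
\]
As $t\ge 2$, this gives the assertion for $u_{e+1}$. If $z_e\equiv\theta'\gamma_{p^e}$ modulo $pD$, then $z_e^p\equiv(\theta'\gamma_{p^e})^p$ modulo $p^2D$, which gives the assertion for $z_{e+1}$. So \eqref{uz} holds.

For a multi-index $\alpha$, write $\alpha_l=\sum_e\alpha_{l,e}p^e$ in base $p$, and set
\[
z^\alpha=\prod_{l,e}z_e(f_l)^{\alpha_{l,e}},\qquad u^\alpha=\prod_{l,e}u_e(f_l)^{\alpha_{l,e}} .
\]
Then $\phi(z^\alpha)=p^{|\alpha|}u^\alpha$, and $z^\alpha$ is congruent modulo $pD$ to a unit times $\gamma_\alpha$. This proves $\sF^m\subset\bar\sN^m$.

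Assume now that $x\in V$. By \eqref{uz}, the $u^\alpha$ are expressed in the basis \eqref{free} by a triangular matrix with units on the diagonal. So they also form a basis. Suppose that $\sF^j_x=\bar\sN^j_x$ for $j\le m$, and let $\xi\in\sN^{m+1}_x$. Since $\xi\in\sN^m_x$, it is an $A$-linear combination of the $z^\alpha$ with $|\alpha|\ge m$, up to an element of $p\sN_x^{m-1}$ (of $pD$ if $m=0$). Repeating this, we write
\[
\xi=\sum_{|\alpha|\le m}b_\alpha\,p^{m-|\alpha|}z^\alpha+\eta,\qquad b_\alpha\in A,
\]
where $\eta$ lies in the ideal generated by the $p^jz^\alpha$ with $j+|\alpha|>m$. Thus $\eta$ lies in $\sN_x^{m+1}$ and reduces into $\sF_x^{m+1}$. Applying $p^{-m}\phi$, we find $\sum\phi(b_\alpha)u^\alpha\in pD$. Hence $b_\alpha^p\in(p,f_1^p,\dots,f_c^p)$ for all $\alpha$. The Frobenius of the regular local ring $A/p$ is faithfully flat, so $b_\alpha\in\sJ_x$. Therefore $\xi$ reduces into $\sF_x^{m+1}$, which completes the induction.
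\end{proof}

\begin{claim}\label{coherent}
\begin{itemize}
\item[(i)] If $m,b\ge0$ and $m+b\le\kappa$, then $H^n(X,\sQ_m(-b-1))=0$.
\item[(ii)] There is an integer $C\ge 1$ such that for all $m\ge1$, $l<n$ and $t>Cm^3$, multiplication by $x_0^{Cm^3}$ is zero on $H^l(X,\sQ_m(-t))$.
\end{itemize}
\end{claim}

\begin{proof}
Let $\sG$ be one of the quotients of $\Gamma^j(\sI/\sI^2)$ in Claim \ref{nygaard}.

(i) There is a map from a sum of copies of $\sO_X(-jd)$ to $\sG$ which is surjective over $V$. Its cokernel has dimension $<n$, so all its twists are surjective on $H^n$. For the same reason, $H^n(X,\sO_X(-t))=0$ for every $t\le a$. We conclude since
\[
jd+b+1\le(m-1+b)d+1\le(\kappa-1)d+1\le a .
\]

(ii) Let $S=k[x_0,\dots,x_N]$, and let $R$ be the homogeneous coordinate ring of $X$. The ring $R[1/x_0]$ is Cohen--Macaulay of pure codimension $N-n$ in $S[1/x_0]$. So some power $x_0^{c_1}$ kills ${\rm Ext}^l_S(R,S)$ for all $l>N-n$. By local duality it kills $H^l_{\mathfrak m}(R)$ for $l\le n$. Hence it kills $H^l(X,\sO_X(-t))$ for $l<n$ and $t>c_1$.

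On the affine scheme $V$, the sheaf $\sI/\sI^2$ is a direct summand of a free module. Clearing denominators, we find $c_2$ such that
\[
x_0^{2c_2}:(\sI/\sI^2)(-c_2)\to(\sI/\sI^2)(c_2)
\]
factors through a free $\sO_X$-module of finite rank. We apply $\Gamma^j$. A map from $\Gamma^j(\sI/\sI^2)(-jc_2)$ to $\sO_X$ factors through $\sG(-jc_2)$, because $\sO_X$ has no nonzero section supported on $Y$. So $x_0^{2jc_2}:\sG(-jc_2)\to\sG(jc_2)$ factors through a free $\sO_X$-module as well. Consequently, for $c=c_1+2jc_2$, the element $x_0^c$ kills $H^l(X,\sG(-t))$ whenever $l<n$ and $t>c$. Such exponents $c$ add up in extensions, and there are at most $m^2$ sheaves $\sG$, each with $j<m$.
\end{proof}

Let $\hD=\varprojlim\sD/p^m$, and let $\hN^m$ be the kernel of $\hD\to\sQ_m$. These sheaves are supported on $X$ and have no $p$-torsion. There is a divided Frobenius $\phi_m=p^{-m}\phi:\hN^m\to\hD$. For $I\subset\{1,\dots,N\}$ we put
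\[
E_I=H_0+\sum_{j\in I}H_j .
\]
Since $\phi^*E_I=pE_I$, the maps $\phi$ and $\phi_m$ extend to the twists by $\sO_P(-E_I)$.

\begin{claim}\label{bijective}
Let $E=E_I$ with $|I|=b$. Let $L$ be a finite extension of $\Q_p$, and let $\mu\in L^\times$ satisfy $v(\mu)<\kappa-b$. Then $\mu-\phi$ is bijective on $H^l(X,\hD(-E))\otimes_{\Z_p}L$ for every $l$.
\end{claim}

\begin{proof}
Let $\sO_L$ be the ring of integers of $L$, with uniformizer $\pi$. The module $M=H^l(X,\hD(-E))\otimes_{\Z_p}\sO_L$ is computed by a finite \v Cech complex of complete modules, so it is derived $\pi$-complete. We use the derived Nakayama lemma: a derived complete complex whose derived reduction modulo $\pi$ vanishes is zero, and a derived complete module $M'$ is generated by any finite set which generates $M'/\pi$ (see \cite[Section 091N]{St}). In particular $1-\epsilon w$ is bijective on $M$ for every endomorphism $w$ and every $\epsilon\in\pi\sO_L$. This settles the case $v(\mu)<0$, so we assume $\kappa>b$. For $l>n$ one has $M=0$.

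Let $l<n$. Choose $e$ so large that, with $m=\kappa(e+1)$ and $c=Cm^3$, one has $p^e>2c$. By Claim \ref{coherent}(ii), the image of
\[
H^l(X,\hD(-E-2cH_0))\to H^l(X,\hD(-E-cH_0))
\]
lifts to $H^l(X,\hN^m(-E-cH_0))$. Two lifts differ by a class coming from $H^{l-1}(X,\sQ_m(-E-cH_0))$. By the same claim, they have the same image in $H^l(X,\hN^m(-E))$. So the natural map to $H^l(X,\hD(-E))$ lifts to a homomorphism
\[
H^l(X,\hD(-E-2cH_0))\to H^l(X,\hN^m(-E)).
\]
Now $\phi^e$ factors through $\hD(-E-2cH_0)$, since $p^eE\ge E+2cH_0$. Composing with $\phi_m$, we obtain an endomorphism $w$ of $M$ such that $\phi^{e+1}=p^mw$. Then
\[
\mu^{e+1}-\phi^{e+1}=\mu^{e+1}\big(1-(p^\kappa/\mu)^{e+1}w\big)
\]
is bijective on $M[1/p]$, and so is its factor $\mu-\phi$.

Let $l=n$. Put $m=\kappa-b$ and $M'=H^n(X,\hN^m(-E))\otimes_{\Z_p}\sO_L$. The natural map $\iota:M'\to M$ is surjective by Claim \ref{coherent}(i). Its kernel is finite, as $\sQ_m$ is coherent and killed by $p^m$. Consider
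\[
g=\iota-(p^m/\mu)\,\phi_m:M'\to M,\qquad\text{so that}\quad \mu g=(\mu-\phi)\iota .
\]
The maps $g$ and $\iota$ have the same derived reduction modulo $\pi$. Hence $g$ is surjective, and its kernel $K$ has the same derived reduction as $\ker\iota$. So $K/\pi$ and $K[\pi]$ are finite of the same order. As $K$ is derived complete, it is finitely generated, and of rank $0$. Thus $g$ and $\iota$ both become isomorphisms after inverting $p$, and the same follows for $\mu-\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Let $]X[$ be the tube of $X$ in the rigid generic fibre of $P$ (see \cite{LS}). It is the admissible union, for $\nu\ge1$, of the closed tubes $[X]_\nu$ defined by $|f|\le|p|^{1/\nu}$ for $f\in\sJ$. Let $\sT_\nu$ be the direct image on $X$ of the structure sheaf of $[X]_\nu$. There are continuous ring homomorphisms
\[
\sT_\nu\to\hD[1/p]\quad(\nu\ge p),\qquad \hD[1/p]\to\sT_1,\qquad \phi^e:\sT_1\to\sT_\nu\quad(p^e\ge\nu).
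\]
The first one exists because $f^p/p\in\sD$, the second one because $\gamma_t(f)=\gamma_t(p)(f/p)^t$, and the third one because $\phi^e(f)\equiv f^{p^e}$ modulo $p$. They are determined by their restrictions to $\sO_P$, so they commute with $\phi$.

For $\nu\ge p$ we thus get maps in both directions between $H^l([X]_\nu,\sO(-E_I))$ and $H^l(X,\hD(-E_I))[1/p]$. They commute with $\phi$, and both composites equal $\phi^e$. As $\phi^e$ acts invertibly on the kernel and on the cokernel of $\mu-\phi$, Claim \ref{bijective} holds for $H^l([X]_\nu,\sO(-E_I))$ as well. Passing to the derived limit over $\nu$, it holds for $H^l(]X[,\sO(-E_I))$.

The rigid cohomologies of $X$ and $Y$ are the de Rham cohomologies of $]X[$ and $]X[\,\cap H_0$, with Frobenius induced by $\phi$. Therefore
\[
H^*_{\rig,c}(V)=H^*\big(]X[,\ \Omega^\bullet_P(\log H_0)(-H_0)\big).
\]
One has
\[
\Omega^b_P(\log H_0)(-H_0)=\bigoplus_{|I|=b}\sO_P(-E_I)\cdot\bigwedge_{j\in I}d\log(x_j/x_0),
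\]
and Frobenius acts on each summand as $p^b\phi$. Let $\lambda\in L^\times$ with $v(\lambda)<\kappa$. Taking $\mu=\lambda/p^b$, we see that $\lambda$ minus Frobenius is bijective on the cohomology of every term of this complex, tensored with $L$. So it is bijective on $H^*_{\rig,c}(V)\otimes_{\Q_p}L$, and $\lambda$ is not an eigenvalue.
\end{proof}

It remains to prove the second assertion of Theorem \ref{thm1}. If $d=1$, then $V$ is an affine space of dimension $\ge a$, and this is linear algebra. So let $d\ge2$. We now set $\kappa=\lceil(a-\sum d_j)/d\rceil$ and argue by induction on $s$.

Let ${\rm Nm}$ be the norm form of $\F_{q^d}/\F_q$ in a basis whose first vector is $1$. It has degree $d$ in $d$ variables and is monic in the first one. With new variables $y_{j,l}$ and $w_{j,l}$, we define $V'$ by the equations of $V$ together with
\[
{\rm Nm}(w_{j,1},\dots,w_{j,d})=g_j(x)\,y_{j,1}\cdots y_{j,d-d_j},\qquad j=1,\dots,s .
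\]

\begin{claim}\label{norm}
The number $|V'(k)|$ is divisible by $q^{\kappa+s}$.
\end{claim}

\begin{proof}
The new equations are monic in the $w_{j,1}$. So $V'$ is a local complete intersection of pure dimension, defined in degree $\le d$. The homogeneous coordinate ring $R'$ of its closure is free, on generators of degree $\le s(d-1)$, over a polynomial ring over $R$ in $\sum(d-d_j)+s(d-1)$ variables. The top local cohomology of $R$ lives in degrees $<-a$. Hence that of $R'$ lives in degrees $<-a'$, where $a'=a+\sum(d-d_j)$. Since $\lceil a'/d\rceil=\kappa+s$, Proposition \ref{prop} applies.
\end{proof}

The norm takes the value $0$ once, and each nonzero value $1+q+\dots+q^{d-1}$ times. Put
\[
\beta_j=(q-1)^{d-d_j}(1+q+\dots+q^{d-2}),\qquad \alpha_j=q^{d-d_j}+q\beta_j .
\]
For $x\in V(k)$, the $j$-th equation has $\alpha_j$ solutions if $g_j(x)\neq0$, and $\alpha_j-q\beta_j$ solutions if $g_j(x)=0$. Let $n_J$ be the number of points of $V(k)$ at which the $g_j$ with $j\in J$ vanish. Then
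\[
|V'(k)|=\sum_{J\subset\{1,\dots,s\}}n_J\prod_{j\in J}(-q\beta_j)\prod_{j\notin J}\alpha_j .
\]
Let $J$ be a proper subset, and let $t$ be the number of $j\notin J$ with $d_j=d$. By induction $n_J$ is divisible by $q^{\kappa+t}$. Moreover $q$ divides $\alpha_j$ whenever $d_j<d$. So the term indexed by $J$ is divisible by $q^{\kappa+s}$. By Claim \ref{norm}, the same holds for the term indexed by $\{1,\dots,s\}$. As the $\beta_j$ are prime to $p$, we conclude that $q^\kappa$ divides $n_{\{1,\dots,s\}}$. Theorem \ref{thm1} is proved.

\section{Proof of Theorem \ref{thm2}}

The bundle $N_X(-1)$ is a quotient of $\sO_X^{N+1}$, and its determinant is $\sO_X(n+1-i)$. If $X\ne\P^N$, then
\[
N_X^\vee(n+2-i)\cong{\textstyle\bigwedge^{N-n-1}}\big(N_X(-1)\big)
\]
is globally generated, as asserted. Since $H^0(X,\omega_X(i-1))=0$, part (i) is Proposition \ref{prop} for $V=X\setminus Y$.

For part (ii) we need the cohomology of $X$ in low degrees. In the next two claims we work over $\bar k$ with $\Q_\ell$-coefficients, and we ignore Tate twists. We denote by $h$ the hyperplane class. We call a cohomology group \emph{ambient} if it is zero or spanned by a power of $h$. The first claim is Barth's theorem. We include Deligne's argument, since we need it for schemes of excess dimension in characteristic $p$.

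\begin{claim}\label{barth}
Let $Z\subset\P^\nu$ be a nonempty closed subscheme which is locally defined by $r$ equations. Then $H^m(Z)$ is ambient for $m\le\nu-2r$.
\end{claim}

\begin{proof}
We use two consequences of Artin's vanishing theorem \cite[\S 4.1]{BBD}. Restriction to a locally principal closed subscheme maps ${}^pD^{\ge\delta}$ to ${}^pD^{\ge\delta-1}$. For $K\in{}^pD^{\ge\delta}$ on a projective space, restriction to any hyperplane is injective on $H^m(K)$ for $m<\delta$.

Let $j:B\to\P^{2\nu+1}$ be the inclusion of the set of $[u:u']$ with $u,u'\ne0$ and $[u],[u']\in Z$. It is locally defined by $2r$ equations in the open set $u\neq 0$, $u'\neq0$. So $Rj_*\Q_\ell\in{}^pD^{\ge2\nu+1-2r}$. The linear space $u=u'$ has codimension $\nu+1$, lies in that open set, and meets $B$ in a copy of $Z$. Thus $H^m(B)\to H^m(Z)$ is injective for $m\le\nu-2r$.

For such $m$ and $\alpha\in H^m(Z)$, the class $p_1^*\alpha-p_2^*\alpha$ on $Z\times Z$ therefore vanishes on $B$. As $B\to Z\times Z$ is the $\G_m$-torsor of $\sO(1,-1)$, this class is a multiple of $p_1^*h-p_2^*h$. Restricting to $Z\times\{z\}$, we find that $\alpha$ is constant if $m=0$, and lies in $h\cdot H^{m-2}(Z)$ if $m>0$.
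\end{proof}

\begin{claim}\label{low}
If $2i\ge n+2$, then $H^m(X)$ is ambient for $m\le2i-n-1$.
\end{claim}

\begin{proof}
A smooth Fano variety is rationally chain connected \cite[V.2.13]{Ko}. A rational curve of degree $\ge2$ on $X$ has anticanonical degree $\ge n+2$, so it can be broken while keeping two points fixed \cite[II.5]{Ko}. Hence any two points of $X$, over any algebraically closed field, are joined by a chain of lines.

Let $F$ be the scheme of lines on $X$, let $U\to F$ be the universal line, and let $\sigma$ be the Pl\"ucker class. The fibre $U_x$ of $U\to X$ is a nonempty closed subscheme of $\P(T_xX)=\P^{n-1}$, on which $\sigma$ is the hyperplane class. At a line $\Lambda$, its tangent and obstruction spaces are $H^0$ and $H^1$ of $N_{\Lambda/X}(-1)$. This bundle has Euler characteristic $i-2$. So $U_x$ is locally defined in $\P^{n-1}$ by $n+1-i$ equations, and $\dim U_x\ge i-2$. By Claim \ref{barth}, the powers of $\sigma$ form a basis of the cohomology of every $U_x$ in degrees $\le 2i-n-3$. By proper base change,
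\begin{equation}\label{LH}
H^l(U)=\bigoplus_j H^{l-2j}(X)\,\sigma^j\qquad\text{for } l\le2i-n-3 .
\end{equation}

We argue by induction on $m$. Let $0<m\le2i-n-1$ and $\alpha\in H^m(X)$. On the $\P^1$-bundle $U$ we write $\alpha=\beta_0+h\beta$, with $\beta_0$ and $\beta$ coming from $F$. By \eqref{LH} and induction, $\beta$ is equal on $U$ to a polynomial in $h$ and $\sigma$. The scheme $U\times_FU$ parametrizes lines with two points $x,z$. We indicate pullbacks by subscripts. The projective bundle relation gives $(h_x-h_z)(h_x+h_z-\sigma)=0$. Hence
\begin{equation}\label{Q}
\alpha_x-\alpha_z=(h_x-h_z)\beta=Q(h_x,h_z)
\end{equation}
for a homogeneous polynomial $Q$ with $Q(T,T)=0$. If $m$ is odd, then $Q=0$.

Assume that $m=2j$, and fix a point $y\in X$. Consider the scheme of pairs of lines with points $x,z$, such that the first line contains $y,z$ and the second one contains $z,x$. On it, \eqref{Q} gives
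\begin{equation}\label{Q2}
\alpha_x=Q(h_x,h_z)-Q(0,h_z).
\end{equation}
The lines through any point sweep out a set of dimension $\ge i-1$. So the image of this scheme under $(x,z)$ contains an irreducible subvariety $Z\subset X\times X$ of dimension $\ge2i-2$, on which \eqref{Q2} holds numerically. Let $n_1$ be the dimension of the first projection of $Z$, and let $n_2=\dim Z-n_1$. Both numbers are $\ge2i-2-n\ge j$.

Suppose that the right hand side of \eqref{Q2}, as a polynomial, has degree $t\ge1$ in $h_z$. We multiply \eqref{Q2} by $h_x^{n_1-j+t}h_z^{n_2-t}$ and integrate over $Z$. The left hand side gives $0$. The right hand side gives a nonzero multiple of $\int_Zh_x^{n_1}h_z^{n_2}>0$, a contradiction. So that polynomial does not involve $h_z$. It follows that $Q(h_x,h_z)=\rho\,(h_x^j-h_z^j)$ for some $\rho\in\Q_\ell$.

Subtracting $\rho h^j$ from $\alpha$ if $m$ is even, we may assume that $\alpha_x=\alpha_z$ on $U\times_FU$. Then $p_1^*\alpha-p_2^*\alpha$ vanishes on the scheme of chains of lines of any given length. For large length this proper scheme surjects onto the smooth variety $X\times X$, so pullback is injective. Thus $p_1^*\alpha=p_2^*\alpha$ on $X\times X$, and $\alpha=0$.
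\end{proof}

We now prove (ii). Put $\kappa=\lceil(3i-2n-1)/d\rceil$. We may assume $\kappa\ge1$. Then $2i\ge n+2$, and $m_0:=\min(n,2i-n-1)$ is at least $1$. It suffices to show that the quotient of $H^*_\rig(X)$ by the powers of $h$ has slopes $\ge\kappa$. This is insensitive to finite extensions of $k$. So we may choose successive smooth hyperplane sections
\[
X=X_n\supset X_{n-1}\supset\dots\supset X_{m_0}.
\]
The conormal bundle of $X_m$ in $\P^{N-n+m}$ is the restriction of $N_X^\vee$, and $\omega_{X_m}=\sO(-(i-n+m))$. For $m>m_0$ one has $i-n+m-1\ge3i-2n-1$. By Proposition \ref{prop}, the slopes of $H^*_{\rig,c}(X_m\setminus X_{m-1})$ are then $\ge\kappa$. Therefore
\begin{equation}\label{res}
H^l_\rig(X)\to H^l_\rig(X_{m_0})
\end{equation}
is injective on the part of slope $<\kappa$.

The rigid and the $\ell$-adic Betti numbers of a smooth projective variety agree \cite{KM}. If $l\le m_0$, then $H^l_\rig(X)$ is ambient by Claim \ref{low}. If $l>m_0$, then $H^l_\rig(X_{m_0})$ is ambient, by Poincar\'e duality, the weak Lefschetz theorem and Claim \ref{low}. In view of \eqref{res}, the part of slope $<\kappa$ of $H^l_\rig(X)$ is in both cases zero or spanned by a power of $h$. Theorem \ref{thm2} is proved.

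\section{Gorenstein singularities}

\begin{rmk}\label{rmk}
In Theorem \ref{thm1} one cannot replace ``local complete intersection'' by ``Gorenstein''. The congruence already fails for a normal toric Gorenstein variety with a single singular point.
\end{rmk}

\begin{proof}
Let $V\subset\A^{m^2}$ be the variety of $m\times m$ matrices of rank $\le1$, with $m\ge3$. It is the affine cone over the Segre embedding of $\P^{m-1}\times\P^{m-1}$. So it is normal, toric, Gorenstein, smooth outside the origin, and defined by quadrics. Its closure has $\omega_X=\sO_X(-m-1)$. Thus $d=2$ and $a=m$, and the congruence would hold modulo $q^{\lceil m/2\rceil}$. However,
\[
|V(k)|=1+\frac{(q^m-1)^2}{q-1}\equiv-q \mod q^2 .\qedhere
\]
\end{proof}

\end{document}
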